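\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Prob}[Thm]{Problem}
\newtheorem*{thma}{Main Theorem}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sm}[1]{\left(\begin{smallmatrix}#1\end{smallmatrix}\right)}

\begin{document}

\title[Factorization over Fr\'echet algebras]{Factorization of matrices over Fr\'echet algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the solution of \textsc{Gromov's} \textsc{Vaserstein} problem from finite dimensional reduced Stein spaces to all real or complex commutative Fr\'echet algebras. A matrix in $\SL_n$ over such an algebra is a product of $K$ triangular matrices if and only if its Gelfand transform is. With unitriangular matrices at most two more factors are needed. This number is optimal for every $n$, already for entire functions.
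\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Over a field, Gauss elimination writes a matrix of determinant one as a product of lower and upper unitriangular matrices. Over a commutative ring $R$ such products form a subgroup $E_n(R)$ of $\SL_n(R)$. One would like to know which matrices belong to it, and how many factors they require.

For $R=\C[z_1,\dots,z_d]$ the two groups agree when $n\ge3$, by \textsc{Suslin} \cite{Sus}, and differ when $n=2\le d$, by \textsc{Cohn} \cite{Coh}. For continuous functions on a finite dimensional normal space, \textsc{Vaserstein} \cite{Vas} showed that every null-homotopic matrix factors. \textsc{Gromov} \cite[3.5.G]{Gro} raised the holomorphic question. It was answered by \textsc{Ivarsson} and \textsc{Kutzschebauch} \cite{IK1}: \emph{a null-homotopic holomorphic map from a finite dimensional reduced Stein space to $\SL_n(\C)$ is a product of holomorphic unitriangular matrices.} They also asked how the holomorphic and the continuous numbers of factors are related.

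For $n=2$ the same authors proved in \cite{IK2} that on such spaces a continuous factorization with $K$ factors gives a holomorphic one with $K+2$ factors, and that \textsc{Cohn's} matrix needs one additional factor. For $n\ge3$ their induction on the size of the matrix does not compare the two numbers for a given map. It bounds the holomorphic number by a sum of $n-1$ worst case continuous numbers. Exact values in low dimensions are in \cite{IK2,HKS}. For a commutative complex Banach algebra $E_n$ is the identity component of $\SL_n$ \cite[\S7]{MilK}, and \textsc{Brudnyi} \cite{Bru} bounded the number of factors in terms of $n$ and the dimension of the spectrum. See \cite{HK} for a recent survey.

We show that neither a complex space, nor a bound on the dimension, nor complex scalars are needed, and we determine the loss in the number of factors.

\begin{thma}[see Theorems \ref{t:main} and \ref{t:sharp}]
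Let $A$ be a commutative unital Fr\'echet algebra over $\R$ or $\C$, let $n,K\ge2$, and let $f\in\SL_n(A)$ have Gelfand transform $\hat f$.
\begin{enumerate}
\item[(a)] $f$ is a product of $K$ alternately lower and upper triangular matrices in $\SL_n(A)$ if and only if $\hat f$ is such a product of continuous matrices.
\item[(b)] If $\hat f$ is a product of $K$ continuous unitriangular matrices, then $f$ is a product of $K+2$ unitriangular matrices over $A$. For no $n$ can $K+2$ be replaced by $K+1$, even if $A=\cO(\C^d)$ and $f$ is a polynomial.
\item[(c)] $f\in E_n(A)$ if and only if the unitary part of $\hat f$ is uniformly null-homotopic.
\end{enumerate}
\end{thma}

The theorem applies to arbitrary Stein spaces, possibly non-reduced and of unbounded dimension. Together with \textsc{Vaserstein's} theorem it contains the result of \cite{IK1}. It also applies to continuous families of holomorphic functions, to holomorphic functions smooth up to the boundary, and to holomorphic functions with values in a commutative Banach algebra. For entire functions with real coefficients it shows that every matrix in $\SL_n$ factors if $n\ge 3$, while this is false for $n=2$. For complex Banach algebras, the case $n=2$, $K=3$ of (a) amounts to the reducibility criterion of \textsc{Corach} and \textsc{Su\'arez} \cite{CoS}.

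The proof has two parts. First, allowing diagonal entries turns the factorization problem into a single inequality $P(z)\ne0$, for which we construct a global dominating spray. This removes the stratifications and the induction on $n$ used in \cite{IK1}. Second, we prove an Oka principle for such inequalities over Fr\'echet algebras. The use of sprays for approximation and gluing is due to \textsc{Gromov} \cite{Gro}; see also \cite{FP}. Oka principles for Banach algebras and homogeneous targets go back to \textsc{Arens}, \textsc{Royden}, \textsc{Novodvorskii} and \textsc{Taylor}; see \cite{Tay}. In place of function theory in several variables we split Laurent polynomials, as in \textsc{Tate's} acyclicity theorem \cite{Tat}.

Section \ref{s:overview} reduces parts (a) and (c) and the bound in (b) to one proposition. Section \ref{s:sprays} derives that proposition from two results, proved in sections \ref{s:spray} and \ref{s:oka}. Section \ref{s:real} treats real entire functions, and section \ref{s:number} shows that two additional factors can be necessary.

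\section{Statement of the result and overview of the proof}\label{s:overview}

All algebras are commutative and unital, and complex algebras are regarded as real ones. A \emph{Fr\'echet algebra} is a complete algebra $A$ whose topology is given by an increasing sequence of submultiplicative seminorms $\|\cdot\|_j$. It is the inverse limit of the corresponding Banach completions $A_j$. An element is invertible in $A$ if it is invertible in every $A_j$.

Let $M(A)$ be the set of \emph{characters}, that is, continuous unital $\R$-algebra homomorphisms $\chi\colon A\to\C$, and put $\hat a(\chi)=\chi(a)$. For a Banach algebra $B$ the compact space $M(B)$ is the maximal ideal space of $B\otimes_\R\C$. So finitely many elements generate the unit ideal of $B$ exactly when their Gelfand transforms have no common zero. We have $M(A)=\bigcup_jM(A_j)$. Put
$$\cC_A=\{\varphi\colon M(A)\to\C\ :\ \varphi(\bar\chi)=\overline{\varphi(\chi)},\ \varphi\text{ is continuous on each }M(A_j)\}.$$
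If $A$ is complex, then $M(A)$ is the disjoint union of the usual spectrum and its conjugate. In that case $\cC_A$ consists of complex functions on the usual spectrum, with no symmetry condition.

For a ring $R$ let $T^-(R),T^+(R)\subset\SL_n(R)$ be the lower and upper triangular groups, and let $U^\pm(R)$ be their unitriangular subgroups. A \emph{$K$-factorization over $R$} is an expression $f=b_1\cdots b_K$ with $b_j\in T^-(R)$ for odd $j$ and $b_j\in T^+(R)$ for even $j$. It is \emph{unitriangular} if all $b_j$ are. Conjugation by an antidiagonal matrix transfers our results to products that start with an upper triangular factor.

By the Gram--Schmidt process, each $g\in\SL_n(\cC_A)$ is uniquely of the form $\kappa(g)\beta$, where $\kappa(g)\in\SL_n(\cC_A)$ is unitary and $\beta\in T^+(\cC_A)$ has positive diagonal. Give the group of unitary matrices in $\SL_n(\cC_A)$ the metric of uniform convergence on all of $M(A)$. The elements in the path component of the identity are called \emph{uniformly null-homotopic}.

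\begin{Thm}\label{t:main}
Let $A$ be a Fr\'echet algebra, $n,K\ge2$ and $f\in\SL_n(A)$.
\begin{enumerate}
\item[(a)] $f$ has a $K$-factorization over $A$ if and only if $\hat f$ has one over $\cC_A$.
\item[(b)] In that case $f$ has a unitriangular $(K+2)$-factorization over $A$.
\item[(c)] $f\in E_n(A)$ if and only if $\kappa(\hat f)$ is uniformly null-homotopic.
\end{enumerate}
\end{Thm}

Recall \textsc{Vaserstein's} theorem \cite[Theorem 4]{Vas}: there is a number $L(n,d)$ such that every null-homotopic continuous map from a normal space of dimension at most $d$ to $\SL_n(\C)$ has a continuous unitriangular $L(n,d)$-factorization.

\begin{Cor}\label{c:stein}
Let $X$ be a second countable Stein space, not necessarily reduced or finite dimensional. Then Theorem \ref{t:main} holds for $A=\cO(X)$, with $\cC_A$ the algebra of continuous functions on $X$. If $\dim X=m<\infty$, then every null-homotopic $f\in\SL_n(\cO(X))$ has a unitriangular factorization with $L(n,2m)+2$ factors.
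\end{Cor}

\begin{proof}
The continuous complex linear characters of the Fr\'echet algebra $\cO(X)$ are the evaluations at points \cite{For}. The points that give characters of $A_j$ form a closed set on which every holomorphic function is bounded. By holomorphic convexity this set is compact, so its topology is the Gelfand topology. Every compact subset of $X$ lies in one of these sets. This identifies $\cC_A$, and the last claim follows from \textsc{Vaserstein's} theorem.
\end{proof}

The next corollary is proved in section \ref{s:real}.

\begin{Cor}\label{c:real}
Let $A$ be the algebra of entire functions on $\C^d$ with real Taylor coefficients. Then $\SL_n(A)=E_n(A)$ for $n\ge3$. A matrix $f\in\SL_2(A)$ lies in $E_2(A)$ if and only if a continuous argument of $f_{11}+if_{21}$ is bounded on $\R^d$.
\end{Cor}

Thus $\sm{\cos z&-\sin z\\ \sin z&\cos z}$ does not factor over this algebra, although it is null-homotopic in $\SL_2(A)$. So uniformity cannot be dropped from (c).

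We use the standard coordinates on Bott--Samelson cells, as in \cite{CGGS}. The \emph{$i$-block} of a matrix is its submatrix in rows and columns $i,i+1$. Let $p_i(t)$ have $i$-block $\sm{t&-1\\1&0}$ and agree with the identity elsewhere. For $b\in T^+(R)$, direct multiplication gives
\begin{equation}\label{e:push}
b\,p_i(t)=p_i(t')\,b',\qquad t'=\frac{b_{ii}t+b_{i,i+1}}{b_{i+1,i+1}},
\end{equation}
where $b'\in T^+(R)$ has the diagonal of $b$ with the entries $i$ and $i+1$ exchanged. Since $\det b=1$, both $t'$ and $b'$ are polynomials in $(b,t)$ with integer coefficients.

For a word $\mathbf i=(i_1,\dots,i_l)$ put $p_{\mathbf i}(z)=p_{i_1}(z_1)\cdots p_{i_l}(z_l)$. Fix a reduced word $\mathbf i_0$ for the longest permutation, and let $w=p_{\mathbf i_0}(0)$, a signed antidiagonal matrix. Then $p_{\mathbf i_0}(z)w^{-1}$ is a product of elementary matrices with entries $\pm z_k$, one for each positive root. Hence
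\begin{equation}\label{e:cell}
\{p_{\mathbf i_0}(z):z\in R^{n(n-1)/2}\}=U^+(R)\,w,\qquad w^{-1}U^\pm(R)\,w=U^\mp(R).
\end{equation}
Let $\Delta(g)$ be the product of the leading principal minors of $g$. A matrix $g\in\SL_n(R)$ lies in $T^-(R)T^+(R)$ exactly when $\Delta(g)$ is a unit.

\begin{Lem}\label{l:algebra}
Let $f\in\SL_n(R)$ and $K\ge2$. Let $\mathbf i$ be the word $\mathbf i_0$ repeated $K-2$ times, and let $l$ be its length.
\begin{enumerate}
\item[(i)] $f$ has a $K$-factorization over $R$ if and only if $\Delta(fw^{2-K}p_{\mathbf i}(z))$ is a unit for some $z\in R^l$.
\item[(ii)] In that case $f$ has a unitriangular $(K+2)$-factorization over $R$.
\end{enumerate}
\end{Lem}

\begin{proof}
Diagonal matrices normalize $U^\pm$. So $f$ has a $K$-factorization exactly when $f=u_1tu_2\cdots u_K$, with $t$ diagonal and the $u_j$ alternately in $U^-$ and $U^+$. Equivalently, $\Delta(fu_K^{-1}\cdots u_3^{-1})$ is a unit for some $u_3,\dots,u_K$. By \eqref{e:cell} the products $u_K^{-1}\cdots u_3^{-1}$ form the set $w^{2-K}(U^+w)^{K-2}$. This gives (i).

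For (ii) it suffices to recall why $t\in U^-U^+U^-U^+$. We have
$$\sm{a&0\\0&a^{-1}}=\sm{1&0\\a^{-1}-1&1}\sm{1&1\\0&1}\sm{1&0\\a-1&1}\sm{1&-a^{-1}\\0&1}.$$
Write $t=\mathrm{diag}(a,a^{-1},1,\dots,1)\,t'$ with $t'$ in the lower right copy of $\SL_{n-1}$, and factor $t'$ by induction. This copy normalizes the group of unitriangular matrices that differ from the identity only in the first row, and likewise for the first column. So the two products of four factors can be interleaved into one. (This device is \textsc{Tavgen's} \cite{Tav}.)
\end{proof}

\begin{Prop}\label{p:main}
Let $A$ be a Fr\'echet algebra, $g\in\SL_n(A)$, and $\mathbf i$ a word of length $l$. If $\Delta(\hat g\,p_{\mathbf i}(\varphi))$ has no zero for some $\varphi\in\cC_A^l$, then $\Delta(g\,p_{\mathbf i}(z))$ is invertible for some $z\in A^l$.
\end{Prop}

\begin{proof}[Proof of Theorem \ref{t:main}]
Parts (a) and (b) follow from Lemma \ref{l:algebra} and Proposition \ref{p:main}.

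Suppose that $\kappa(\hat f)$ is uniformly null-homotopic. Subdividing the homotopy writes it as a finite product of matrices uniformly close to the identity. Each of these lies in $T^-(\cC_A)T^+(\cC_A)$. So $\hat f$ has a $K$-factorization for some $K$, and (b) gives $f\in E_n(A)$.

Conversely, let $f\in E_n(A)$. Since $w$ has finite order, \eqref{e:cell} shows that $\hat f$ is a finite product of matrices $p_i(t)$ with $t\in\cC_A$. Applying \eqref{e:push} to the triangular part of $g$ gives $\kappa(g\,p_i(t))=\kappa(g)\,\kappa(p_i(t'))$ for some $t'\in\cC_A$. The last factor takes values in a copy of $\SU(2)$, where its first column is proportional to $(t',1)$. In particular it omits $-1$. Contracting along shortest geodesics of $\SU(2)$ commutes with complex conjugation and is uniformly Lipschitz in time. So $\kappa(p_i(t'))$ is uniformly null-homotopic, and by induction so is $\kappa(\hat f)$.
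\end{proof}

\section{Sprays over Fr\'echet algebras}\label{s:sprays}

The following is an algebraic form of \textsc{Gromov's} dominating sprays. A superscript $\chi$ means that the character $\chi$ is applied to the coefficients.

\begin{Def}
An \emph{elliptic pair} over $A$ consists of a polynomial $P\in A[z_1,\dots,z_l]$ and an $l$-tuple $s(z,t)$ of power series over $A$ in $z$ and $t=(t_1,\dots,t_N)$. The series must converge absolutely on every polydisc in every seminorm, and $s(z,0)=z$. For all $\chi\in M(A)$ and $z\in\C^l$ with $P^\chi(z)\neq0$ we require that
\begin{enumerate}
\item[(i)] $P^\chi(s^\chi(z,t))\ne0$ for all $t\in\C^N$, and
\item[(ii)] the matrix $\partial_ts^\chi(z,0)$ has rank $l$.
\end{enumerate}
\end{Def}

A continuous homomorphism from $A$ to a Banach algebra $B$ carries an elliptic pair to an elliptic pair. The set
$$Z(B)=\{z\in B^l:P(z)\text{ is invertible}\}$$
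is open. By (i), the smooth map $s\colon B^l\times B^N\to B^l$ sends $Z(B)\times B^N$ into $Z(B)$. For $z\in Z(B)$, the maximal minors of $\partial_ts(z,0)$ generate the unit ideal by (ii). So this matrix has a right inverse with entries in $B$.

We prove the next two results in sections \ref{s:spray} and \ref{s:oka}.

\begin{Lem}\label{l:spray}
For every $g\in\SL_n(A)$ and every word $\mathbf i$, the polynomial $P(z)=\Delta(g\,p_{\mathbf i}(z))$ belongs to an elliptic pair over $A$.
\end{Lem}

\begin{Thm}\label{t:oka}
For an elliptic pair over a Banach algebra $B$, the Gelfand transform $Z(B)\to Z(\cC_B)$ is bijective on path components.
\end{Thm}

We also need an approximation lemma of Runge type.

\begin{Lem}\label{l:runge}
Consider an elliptic pair over a Banach algebra $B$, and a continuous homomorphism $\pi\colon B\to B'$ of Banach algebras with dense image. Let $z\in Z(B)$, and let $\gamma$ be a path in $Z(B')$ starting at $\pi(z)$. Then $\gamma$ is a uniform limit of paths $\pi\circ\tilde\gamma$, where $\tilde\gamma$ is a path in $Z(B)$ starting at $z$.
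\end{Lem}

\begin{proof}
The right inverse of $\partial_ts$ and the implicit function theorem give, near each point of $Z(B')$, a continuous solution $t(v,v')$ of $s(v,t)=v'$ with $t(v,v)=0$. Hence there are $0=\theta_0<\dots<\theta_m=1$ and continuous maps $\tau_j\colon[\theta_{j-1},\theta_j]\to (B')^N$ with $\tau_j(\theta_{j-1})=0$ and
$$\gamma(\theta)=s(\gamma(\theta_{j-1}),\tau_j(\theta)).$$
Approximate $\tau_j$ by the image of a polygonal path $\tilde\tau_j$ in $B^N$ starting at $0$. Put $\tilde\gamma(0)=z$, and recursively $\tilde\gamma(\theta)=s(\tilde\gamma(\theta_{j-1}),\tilde\tau_j(\theta))$. This path lies in $Z(B)$. By continuity of $s$ over $B'$, its image tends to $\gamma$ as $\pi\circ\tilde\tau_j\to\tau_j$ for all $j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:main}]
Take the elliptic pair of Lemma \ref{l:spray}. By Theorem \ref{t:oka}, the restriction of $\varphi$ to $M(A_j)$ determines a path component $C_j$ of $Z(A_j)$, and $C_{j+1}$ maps into $C_j$. The image is dense by Lemma \ref{l:runge}.

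Choose successively $z^{(j)}\in C_j$ and $r_j>0$, for $j\ge1$, so that the closed ball of radius $r_j$ about $z^{(j)}$ lies in $Z(A_j)$ and
$$\|z^{(j+1)}-z^{(j)}\|_j\le2^{-j}\min(r_1,\dots,r_j).$$
In each $A_i^l$ the sequence converges to a point of the $i$-th ball. The limits are compatible and define $z\in A^l$. Then $P(z)$ is invertible in every $A_i$, hence in $A$.
\end{proof}

\section{Proof of Lemma \ref{l:spray}}\label{s:spray}

It is enough to treat $g$ as a complex variable. We construct an entire map $S(g,z,t)$ on $\C^{n^2}\times\C^l\times\C^N$, with real Taylor coefficients and $S(g,z,0)=z$, which has properties (i) and (ii) for every $g\in\SL_n(\C)$. Substituting the given element of $\SL_n(A)$ for $g$ then yields the elliptic pair.

For $(g,z)\in\SL_n(\C)\times\C^l$ put $y_j=g\,p_{i_1}(z_1)\cdots p_{i_j}(z_j)$ and $y=y_l$. Where $\Delta(y)\ne0$, write $y=\lambda\beta$ with $\lambda\in U^-$ and $\beta\in T^+$.

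Fix $j$, and put $i=i_j$ and $p=p_i(z_j)$. For $b\in T^+(\C)$, repeated use of \eqref{e:push} gives
\begin{equation}\label{e:sigma}
y_{j-1}\,b\,p_{i_j}(z_j)\cdots p_{i_l}(z_l)\in g\,p_{\mathbf i}(\sigma_j(b,z))\,T^+(\C).
\end{equation}
Here $\sigma_j$ is a real polynomial map, $\sigma_j(1,z)=z$, and $\sigma_j$ does not change $z_1,\dots,z_{j-1}$. We look for one-parameter groups in $T^+$ which move $z_j$ and along which $\Delta$ stays nonzero.

Let $\pi\in\SL_n(\mathbb Z)$ be a signed permutation matrix, and put
$$O_{j,\pi}=\{(g,z):\Delta(y)\ne0,\ \Delta(\pi^{-1}\lambda^{-1}y_j)\ne0\}.$$
After clearing denominators, this set is $\{D\ne0\}$ for a real polynomial $D$. A suitable row permutation makes the leading minors of any invertible matrix nonzero. So for fixed $j$ the sets $O_{j,\pi}$ cover $\{\Delta(y)\ne0\}$.

On $O_{j,\pi}$ write $\pi^{-1}\lambda^{-1}y_j=\lambda'\beta'$ with $\lambda'\in U^-$ and $\beta'\in T^+$. Write the $i$-block of $\beta'$ as $\sm{\mu_1&u\mu_2\\0&\mu_2}$. Let $E_0$ have $i$-block $\sm{u/2&0\\1&-u/2}$ and be zero elsewhere. Define
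$$E=p\,\beta'^{-1}E_0\,\beta'p^{-1}.$$
All factors lie in the algebra of matrices that are upper triangular except for the entry $(i+1,i)$. On this algebra, taking the $i$-block is multiplicative. The $i$-blocks of $\beta'^{-1}E_0\beta'$ and of $E$ are therefore
$$\begin{pmatrix}-u/2&0\\ \mu_1/\mu_2&u/2\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}u/2&-\mu_1/\mu_2-uz_j\\0&-u/2\end{pmatrix}.$$
So $E$ is upper triangular and traceless. By \eqref{e:push}, the $j$-th coordinate of $\sigma_j(e^{tE},z)$ has derivative
\begin{equation}\label{e:der}
(E_{ii}-E_{i+1,i+1})z_j+E_{i,i+1}=-\mu_1/\mu_2\ne0
\end{equation}
at $t=0$.

Since $\lambda^{-1}y_{j-1}=\pi\lambda'\beta'p^{-1}$, the left side of \eqref{e:sigma} with $b=e^{tE}$ equals
$$y_{j-1}e^{tE}y_{j-1}^{-1}\lambda\beta=\lambda\cdot\pi\left(\lambda'e^{tE_0}\lambda'^{-1}\right)\pi^{-1}\cdot\beta .$$
The matrix in parentheses is invertible and lower triangular, so none of its principal minors vanishes. Its conjugate by $\pi$ therefore has nonzero leading minors. Hence
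\begin{equation}\label{e:stay}
\Delta\big(g\,p_{\mathbf i}(\sigma_j(e^{tE},z))\big)\ne0\qquad\text{for all }t\in\C.
\end{equation}

The entries of $E$ are regular functions on $O_{j,\pi}$, defined over $\R$. For large $\nu$, the matrix $D^\nu E$ is therefore a real polynomial on $\SL_n(\C)\times\C^l$ that vanishes outside $O_{j,\pi}$. Extend it to a real polynomial $\tilde E$ on $\C^{n^2}\times\C^l$ with upper triangular traceless values, and put
$$S_{j,\pi}(g,z,t)=\sigma_j(e^{t\tilde E(g,z)},z).$$
This map is entire with real coefficients. For $g\in\SL_n(\C)$ it preserves the condition $\Delta(y)\ne0$: on $O_{j,\pi}$ by \eqref{e:stay}, and elsewhere because it fixes $z$. On $O_{j,\pi}$, its $t$-derivative at $0$ has vanishing coordinates $1,\dots,j-1$ and, by \eqref{e:der}, a nonzero $j$-th coordinate. So these derivatives, for all $j$ and $\pi$, span $\C^l$ wherever $\Delta(y)\neq0$. Let $S$ be the composition of all the $S_{j,\pi}$, each with its own variable $t$. \qed

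\section{Proof of Theorem \ref{t:oka}}\label{s:oka}

Write $M=M(B)$. We will pass from $B$ to $\cC_B$ by adjoining functions $|\hat y|$, with $y$ invertible, one at a time. Each step involves only one variable.

Fix an invertible $y\in B$. For an interval $J=[r,r']\subset(0,\infty)$, possibly a point, define
$$\|b\|_J=\inf\Big\{\sum_k\|b_k\|\max(r^k,r'^k)\ :\ b=\sum_{k\in\mathbb Z}b_ky^k,\ b_k\in B,\text{ a finite sum}\Big\}.$$
This is a submultiplicative seminorm with $\|b\|_J\le\|b\|$. Let $B_J$ be the completion, which may be zero. Testing on powers of $y$ and $y^{-1}$ shows that a character bounded by $\|\cdot\|_J$ has $|\chi(y)|\in J$, and the converse is immediate. Thus
$$M(B_J)=M_J:=\{\chi\in M:|\chi(y)|\in J\}.$$
The preimage of $Z(B_J)$ in $B^l$ is therefore
$$G_J=\{z\in B^l:\chi(P(z))\ne0\text{ for all }\chi\in M_J\}.$$

Let $r<c<r'$, and put $J_1=[r,c]$, $J_2=[c,r']$ and $J_0=\{c\}$. Write $B_i$, $G_i$, $\|\cdot\|_i$ for the objects attached to $J_i$. The natural maps $B_1\to B_0$ and $B_2\to B_0$ do not increase norms and have dense image. We omit them from the notation.

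\begin{Lem}\label{l:split}
Every element of $B_0$ is the difference of an element of $B_1$ and an element of $B_2$. If $v_1\in B_1$ and $v_2\in B_2$ agree in $B_0$, then $(v_1,v_2)$ is a limit of pairs $(b,b)$ with $b\in B$.
\end{Lem}

\begin{proof}
Let $d\in B$ and $\varepsilon>0$. Separating the terms with $k\ge0$ from those with $k<0$ gives $d=d_1+d_2$ with $d_i\in B$ and $\|d_1\|_1+\|d_2\|_2\le\|d\|_0+\varepsilon$. An element of $B_0$ is the sum of an absolutely convergent series of elements of $B$, and splitting each term proves the first claim. For the second, choose $b_i\in B$ close to $v_i$ in $B_i$. Split $d=b_1-b_2$, which is small in $B_0$, and take $b=b_1-d_1=b_2+d_2$.
\end{proof}

\begin{Lem}\label{l:merge}
Let $\Pi$ be the space of paths $\gamma\colon[0,1]\to G_0$ with $\gamma(0)\in G_1$ and $\gamma(1)\in G_2$. Every path component of $\Pi$ contains a constant path.
\end{Lem}

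\begin{proof}
Let $F$ be the Banach space of triples $(z_1,\gamma,z_2)$, where $z_i\in B_i^l$ and $\gamma$ is a path from $z_1$ to $z_2$ in $B_0^l$. Let $O\subset F$ be the open set where $z_i\in Z(B_i)$ and $\gamma$ lies in $Z(B_0)$. The bounded linear map
$$C([0,1],B^l)\to F,\qquad\gamma\mapsto(\gamma(0),\gamma,\gamma(1)),$$
has dense image, and $\Pi$ is the preimage of $O$. By polygonal approximation, $\Pi\to O$ is bijective on path components. So it suffices to join a given $(z_1,\gamma,z_2)\in O$ to a triple $(z,z,z)$ with $z\in B^l$.

Choose $\varepsilon>0$ such that $Z(B_1)$ contains the $\varepsilon$-ball about $z_1$ and $Z(B_0)$ contains the $\varepsilon$-neighbourhood of $\gamma$. Consider the map
$$B_0^l\times B_1^l\times B_2^N\to B_0^l\times B_0^l,\qquad(x,v,t)\mapsto(x,\ z_1+v-s(x,t)).$$
We claim that its derivative at $(z_1,0,0)$ is onto. The matrix $D=\partial_ts(z_1,0)$ has entries in $B_1$ and a right inverse $Q$ over $B_1$. Given $e\in B_0^l$, write $Qe=\tau_1-\tau_2$ with $\tau_i\in B_i^N$, by Lemma \ref{l:split}. Then $e=v-D\tau_2$ with $v=D\tau_1\in B_1^l$, which proves the claim.

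By \textsc{Graves'} theorem \cite{Gra}, a $C^1$ map of Banach spaces whose derivative at a point is onto maps neighbourhoods of that point onto neighbourhoods of its image. Hence there is $\delta\in(0,\varepsilon)$ such that, whenever $\|x-z_1\|_0<\delta$, we can find $v\in B_1^l$ and $t\in B_2^N$ with
\begin{equation}\label{e:glue}
z_1+v=s(x,t)\text{ in }B_0^l,\qquad\|v\|_1<\varepsilon,\qquad\max_{0\le\theta\le1}\|s(x,\theta t)-z_1\|_0<\varepsilon .
\end{equation}

Lemma \ref{l:runge} gives a path $z_2^\theta$ in $Z(B_2)$ with $z_2^0=z_2$ and $\|z_2^\theta-\gamma(1-\theta)\|_0<\delta$. The triples
$$\Big(z_1,\ \ \sigma\mapsto\gamma((1-\theta)\sigma)+\sigma\big(z_2^\theta-\gamma(1-\theta)\big),\ \ z_2^\theta\Big),\qquad0\le\theta\le1,$$
lie in $O$. They join the given triple to $(z_1,\text{segment},x)$, where $x=z_2^1$. Take $v$ and $t$ as in \eqref{e:glue}, and continue through the triples
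$$(z_1+\theta v,\ \text{segment},\ s(x,\theta t)),\qquad0\le\theta\le1.$$
These also lie in $O$, since the segments stay in the $\varepsilon$-ball about $z_1$. At $\theta=1$ the segment is a point. By Lemma \ref{l:split} this last triple is a limit of triples $(z,z,z)$ with $z\in B^l$. As $O$ is open, the proof is complete.
\end{proof}

Since $M$ is compact, the set $\mathcal G=\{(\rho,z):z\in G_{\{\rho\}}\}$ is open in $(0,\infty)\times B^l$. Let $\Gamma_J$ be the space of continuous maps $u\colon J\to B^l$ whose graph lies in $\mathcal G$.

\begin{Lem}\label{l:constant}
Every $u\in\Gamma_J$ can be joined in $\Gamma_J$ to a constant map.
\end{Lem}

\begin{proof}
On all sufficiently short subintervals a linear homotopy does this. By induction we may therefore assume that $J=J_1\cup J_2$ as above, and that there are paths $u_i^\theta$ in $\Gamma_{J_i}$ from $u|_{J_i}$ to constants.

Call $(u_1,\gamma,u_2)$ a \emph{broken section} if $u_i\in\Gamma_{J_i}$ and $\gamma$ is a path in $G_0$ from $u_1(c)$ to $u_2(c)$. An element of $\Gamma_J$ is a broken section with constant $\gamma$. Put
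$$\gamma^\theta(\sigma)=u_1^{\theta(1-2\sigma)}(c)\ \text{ for }\sigma\le\tfrac12,\qquad\gamma^\theta(\sigma)=u_2^{\theta(2\sigma-1)}(c)\ \text{ for }\sigma\ge\tfrac12 .$$
The broken sections $(u_1^\theta,\gamma^\theta,u_2^\theta)$ join $u$ to one with constant $u_1$ and $u_2$. Lemma \ref{l:merge} continues this path to a constant element of $\Gamma_J$.

It remains to remove the break. To $(u_1,\gamma,u_2)$ assign the map that equals $u_1$ on $J_1$, equals $u_2$ on $[c+\delta,r']$, and is given by
$$\rho\mapsto u_2(\rho)+\gamma((\rho-c)/\delta)-\gamma(1)\qquad\text{on }[c,c+\delta].$$
This assignment is continuous and fixes the elements of $\Gamma_J$. As $\mathcal G$ is open, it sends a given compact family of broken sections into $\Gamma_J$ once $\delta$ is small. Apply it to the path just constructed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:oka}]
\emph{Surjectivity.} For invertible $y_1,\dots,y_k\in B$, let $B^{(k)}$ be the closed subalgebra of $\cC_B$ generated by the Gelfand transforms of $B$ and by $|\hat y_1|,\dots,|\hat y_k|$. Put $B^{(0)}=B$.

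We first check that $M(B^{(k)})=M$. Let $\psi$ be a character of $B^{(k)}$, let $\chi$ be its pull-back to $B$, and let $h=|\hat y_j|$. All real continuous functions of $h$ belong to $B^{(k)}$, so $\psi(h)$ is a value of $h$. Both $\hat y_j/h$ and its inverse have norm one, so $\psi(h)=|\chi(y_j)|$. Hence $\psi$ is evaluation at $\chi$.

Next, the union of the algebras $B^{(k)}$ over all choices of $y_1,\dots,y_k$ is dense in $\cC_B$. Indeed, the invertible elements span $B$, and $\overline{\hat y}=|\hat y|^2\,\hat y^{-1}$. So the complex span of the union is dense in $C(M)$ by the Stone--Weierstrass theorem. The projection $\varphi(\chi)\mapsto\frac12\big(\varphi(\chi)+\overline{\varphi(\bar\chi)}\big)$ onto $\cC_B$ maps this span into the union.

Thus a given component of $Z(\cC_B)$ contains an element with entries in some $B^{(k)}$. If $k\ge1$, a further approximation lets us assume that this element has the form
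$$\chi\mapsto\chi\big(u(|\chi(y_k)|)\big),$$
where $u$ is a polynomial in one real variable with coefficients in $(B^{(k-1)})^l$. Then $u\in\Gamma_J$, where $\Gamma_J$ is formed with the algebra $B^{(k-1)}$, the element $y_k$ and an interval $J\supset|\hat y_k|(M)$. By Lemma \ref{l:constant}, the same component contains an element of $Z(B^{(k-1)})$. After $k$ steps we reach $Z(B)$.

\emph{Injectivity.} Let $z_0,z_1\in Z(B)$ have Gelfand transforms joined by a path $\varphi_\theta$ in $Z(\cC_B)$. The Banach algebra $\tilde B=C([0,1],B)$ has spectrum $[0,1]\times M$. Define $\lambda\in\tilde B^l$ and $\omega\in\tilde B$ by
$$\lambda(\theta)=(1-\theta)z_0+\theta z_1,\qquad\omega(\theta)=\theta(1-\theta).$$
Since $Z(B)$ is open, we may assume that $\varphi_\theta=\widehat{\lambda(\theta)}$ for $\theta$ near $0$ and $1$. Write $s(z,t)=z+\sum_{|\mu|\ge1}s_\mu(z)t^\mu$, and put
$$\tilde P(x)=P(\lambda+\omega x),\qquad\tilde s(x,t)=x+\sum_{|\mu|\ge1}\omega^{|\mu|-1}s_\mu(\lambda+\omega x)\,t^\mu .$$
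Then $\lambda+\omega\tilde s(x,t)=s(\lambda+\omega x,\omega t)$ and $\partial_t\tilde s(x,0)=\partial_ts(\lambda+\omega x,0)$. So $(\tilde P,\tilde s)$ is an elliptic pair over $\tilde B$.

The map $(\varphi-\hat\lambda)/\omega$, extended by zero, lies in $\cC_{\tilde B}^l$, and $\tilde P$ has no zero along it. By surjectivity for this pair, there is $x\in\tilde B^l$ with $\tilde P(x)$ invertible. Now $\lambda+\omega x$ is a path in $Z(B)$ from $z_0$ to $z_1$.
\end{proof}

\section{Proof of Corollary \ref{c:real}}\label{s:real}

Here $M(A)=\C^d$, with the usual conjugation. Put $k=\kappa(\hat f)$. It maps $\R^d$ into $\SO(n)$. For $n=2$ it is given there by rotation through the argument of $f_{11}+if_{21}$. A uniformly null-homotopic $k$ is a finite product of maps close to the identity, so this angle is then bounded. This proves necessity for $n=2$.

For sufficiency we adapt the argument of \textsc{Calder} and \textsc{Siegel} \cite{CaS} to the presence of conjugation. Let $\mathcal P$ be the space of paths in $\SU(n)$ starting at the identity. Contracting $\C^d$ linearly and joining $k(0)$ to the identity in $\SO(n)$, we get a continuous map $H\colon\C^d\to\mathcal P$ with
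$$H(x)(1)=k(x),\qquad H(\bar x)=\overline{H(x)}.$$
We deform $H$, keeping these identities, until its image is relatively compact. The paths $H(x)$ are then equicontinuous, so $k$ is uniformly null-homotopic and Theorem \ref{t:main}(c) applies.

Let $G$ be $\SU(n)$ with $n\ge2$, or $\SO(n)$ with $n\ge3$. Since $G$ is compact with positive Ricci curvature, its loop space $\Omega G$ is homotopy equivalent to a CW complex $W$ with finite skeleta \cite[Theorem 19.6]{MilM}. This has the following consequence.

\smallskip\noindent
$(\star)$ \emph{For each $j$ and each compact $C\subset\Omega G$ there is a compact $C'\subset\Omega G$ such that every map $(D^j,\partial D^j)\to(\Omega G,C)$ is homotopic, relative to the boundary, to a map into $C'$.}
\smallskip

Indeed, let $\alpha\colon\Omega G\to W$ and $\alpha'\colon W\to\Omega G$ be homotopy inverse. Take a finite subcomplex $W_0$ containing $\alpha(C)$ and the $j$-skeleton. By cellular approximation we may take for $C'$ the union of $\alpha'(W_0)$ and the track of $C$ under a homotopy from the identity to $\alpha'\alpha$.

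Cover $G$ by the interiors of finitely many small closed balls, and trivialize the path fibration over each of them. Triangulate $\C^d$ invariantly under conjugation, with $\R^d$ as a subcomplex. Take the triangulation so fine that $k$ maps each simplex into one of the balls, using $G=\SO(n)$ for simplices in $\R^d$ and $G=\SU(n)$ for the others.

Suppose that $H$ has relatively compact image on the $(j-1)$-skeleton. Apply $(\star)$ on each $j$-simplex in $\R^d$ and on one member of each conjugate pair of $j$-simplices. Use the conjugate deformation on the other member. There are only finitely many trivializations, so the new image of the $j$-skeleton is relatively compact. Extend the deformation over $\C^d$ by homotopy lifting, again simplex by simplex and symmetrically. After the step $j=2d$ we are done if $n\ge3$.

If $n=2$, the paths $H(x)$ with $x\in\R^d$ lie in $\SO(2)$. They deform to the rotations $\theta\mapsto\theta\,\vartheta(x)$, where $\vartheta$ is a continuous argument of $f_{11}+if_{21}$. If $\vartheta$ is bounded, this family is relatively compact. We then run the same induction on the simplices outside $\R^d$ only. \qed

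\section{On the number of factors}\label{s:number}

Let $K_{\cC}(m,n)$ and $K_{\cO}(m,n)$ be, as in \cite{IK1}, the numbers of continuous and of holomorphic unitriangular factors needed for null-homotopic maps on Stein spaces of dimension $m$. Corollary \ref{c:stein} gives
$$K_{\cO}(m,n)\le K_{\cC}(m,n)+2\qquad\text{for all }m\text{ and }n,$$
and the same inequality for each individual map. For individual maps it cannot be improved.

\begin{Thm}\label{t:sharp}
For every $n\ge2$ there is a polynomial map $F\colon\C^{4n-4}\to\SL_n(\C)$ that is a product of four continuous unitriangular matrices but not of five holomorphic ones, whichever type of factor comes first.
\end{Thm}

The example is built from \textsc{Cohn's} matrix. Steps 1--3 extend the analysis of that matrix in \cite{IK2}, which shows a loss of one factor for $n=2$. Step 4 is what excludes a fifth factor.

\begin{proof}
Put $r=n-1$, and take coordinates $x,y,\xi,\eta\in\C^r$. For a row vector $v\in\C^r$ let $U(v)=\sm{1&v\\0&I}$ and $L(v)=U(v)^{\mathrm t}$. Let $x'$ and $y'$ be $x$ and $y$ with the first coordinate replaced by $0$. Define
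$$F=L(\eta)\,U(x')\,C\,L(-y')\,U(\xi),\qquad C=\begin{pmatrix}1-x_1y_1&x_1^2\\-y_1^2&1+x_1y_1\end{pmatrix}\oplus I_{n-2}.$$
Put $a=1-x\cdot y$, where $x\cdot y=\sum x_jy_j$, and $q(x)=(x_1^2,x_2,\dots,x_r)$. The first rows of $F$ and $F^{\mathrm t}$ are
$$(a,\ q(x)+a\xi)\qquad\text{and}\qquad(a,\ -q(y)+a\eta).$$
Both $q$ and $-q$ have degree $2$ as maps from the unit sphere to $\C^r\setminus\{0\}$.

\emph{Step 1: four continuous factors.} Let $\phi\colon\C\to[0,1]$ be continuous, equal to $1$ near $0$ and to $0$ near $1$. Put $\rho=|x_1|^{3\phi(x_1y_1)/2}$ and
$$g_2=\frac{x_1^2}{\rho},\qquad g_3=-\frac{y_1\rho}{x_1},\qquad g_4=\frac{x_1^2-g_2}{1-x_1y_1}.$$
These functions extend continuously by zero to the points where they are undefined. The product $\sm{1&g_2\\0&1}\sm{1&0\\g_3&1}\sm{1&g_4\\0&1}$ has first row $(1-x_1y_1,x_1^2)$. Hence $C=C_1C_2C_3C_4$, with continuous, alternately lower and upper unitriangular factors in the upper left copy of $\SL_2$. This copy normalizes the group of matrices $\sm{I_2&*\\0&I}$ and its transpose. So
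$$F=\big[L(\eta)C_1\big]\,\big[C_1^{-1}U(x')C_1C_2\big]\,\big[C_3C_4L(-y')C_4^{-1}\big]\,\big[C_4U(\xi)\big]$$
is a unitriangular $4$-factorization.

We now show that $F$ has no holomorphic unitriangular $5$-factorization. The same argument applies to $F^{\mathrm t}$, with $(x,\xi,q)$ replaced by $(y,\eta,-q)$. This excludes products for $F$ that start with an upper triangular factor.

Restrict to $\eta=0$, so that we work on $\C^{3r}$. Consider any continuous unitriangular factorization $F=N_1\cdots N_5$. Let $(1,\beta)$ be the first row of $N_2$ and $(1,v)^{\mathrm t}$ the first column of $N_3$. Let $\Lambda$ and $\Lambda'$ be the lower right $r\times r$ blocks of $N_3$ and $N_4$. The first row of $N_1N_2N_3$ is $(1+\beta\cdot v,\ \beta\Lambda)$, and multiplication by $N_4$ keeps its first entry.

The set $Y=\{q(x)+a\xi=0\}$ is a graph over $\{(x,y):x\cdot y\ne1\}$. On $Y$ the first row of $N_1\cdots N_4$ is $(a,0)N_5^{-1}=(a,0)$. Therefore
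\begin{equation}\label{e:quad}
\beta\cdot v=-x\cdot y\qquad\text{on }Y.
\end{equation}
For $c\in\C\setminus\{0,1\}$ and $\varepsilon>0$, let $S(c,\varepsilon)\subset Y$ be the sphere $\{|x|=\varepsilon,\ y=c\bar x/\varepsilon^2\}$, parametrized by $x$. On it $x\cdot y=c$, so $\beta$ maps it to $\C^r\setminus\{0\}$. The degree of this map does not depend on $(c,\varepsilon)$. Call it the \emph{degree of the factorization}.

\emph{Step 2: if $N_5=1$, the degree is $2$.} In this case \eqref{e:quad} holds on all of $\C^{3r}$. So we may move the sphere within $\{x\cdot y\neq0\}$ to $\{|x|=1,\ y=\bar x,\ \xi=0\}$. There $a=0$, so $q(x)=\beta\Lambda\Lambda'$. Since $\Lambda$ and $\Lambda'$ are unitriangular, $\beta$ has the same degree as $q$.

\emph{Step 3: a holomorphic factorization has degree $0$ or $\pm1$.} Use $S(\varepsilon^2,\varepsilon)$ with $\varepsilon$ small. Along $y=\bar x$ we have $\beta\cdot v=-|x|^2$. If $\beta(0)\ne0$, the degree is $0$. If $v(0)\ne0$, the segment from $\beta$ to $-\bar v$ avoids $0$, because its product with $v$ is negative. So the degree is again $0$. If $\beta(0)=v(0)=0$, then the real linear parts of $\beta$ and $v$ along $y=\bar x$ also have product $-|x|^2$. The linear part of $\beta$ is therefore invertible, and the degree is $\pm1$.

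\emph{Step 4: all factorizations have the same degree.} A factorization gives a homotopy of maps $\C^{3r}\to\C^n\setminus\{0\}$ from $(1,0)$ to the first row of $F$. Its $j$-th stage is the first row of
$$N_1\cdots N_{j-1}\big(1+\theta(N_j-1)\big),\qquad0\le\theta\le1.$$
Given two factorizations, of degrees $d_1$ and $d_2$, follow the first homotopy and then the second one backwards. The resulting map $\C^{3r}\times S^1\to\C^n\setminus\{0\}$ is null-homotopic, because the target is simply connected. So it has degree zero on the closed $(2n-1)$-manifold $\Sigma\times S^1$, where
$$\Sigma=\bigcup_{|1-c|=2}S(c,1)\cong S^1\times S^{2r-1}.$$

On $\Sigma$, the first coordinate of either homotopy is $1$ in stages one and two, $1+\theta(a-1)$ in stage three, and $a$ afterwards. As $|a|=2$, it vanishes only in stage three, at $a=-2$ and $\theta=1/3$, and it does so transversally. Its zero set in $\Sigma\times S^1$ thus consists of two copies of $S(3,1)$, with opposite orientations. On each copy the remaining coordinates are $\beta\,(1+(\Lambda-1)/3)$, which has the degree of $\beta$. Counting preimages of a ray in $\{0\}\times\C^r$, we find that the degree on $\Sigma\times S^1$ is $\pm(d_1-d_2)$. Hence $d_1=d_2$.

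By Steps 1, 2 and 4 every factorization has degree $2$. By Step 3 none is holomorphic.
\end{proof}

By Theorem \ref{t:main}, the map $F$ is a product of six holomorphic unitriangular matrices, and of four holomorphic triangular ones. Our example has $K=4$, and we do not know the answer to the following question.

\begin{Prob}
Is there, for every $n\ge2$ and $K\ge5$, a holomorphic map from a Stein manifold to $\SL_n(\C)$ that needs exactly $K$ continuous and $K+2$ holomorphic unitriangular factors?
\end{Prob}

\end{document}
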